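\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Sbar}{\overline{\mathfrak S}}
\newcommand{\Mbar}{\overline{\mathfrak M}}
\newcommand{\Sgn}{\Sbar^{1/r,\mathbf m}_{g,n}}
\newcommand{\bm}{\mathbf m}
\newcommand{\ce}{\mathcal E}
\newcommand{\cl}{\mathcal L}
\newcommand{\co}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\corr}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{nb}[theorem]{Note}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
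\setcounter{tocdepth}{2}

\title[Witten's conjecture on components]{Witten's conjecture on the
components of the moduli of higher spin curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stack of stable $r$-spin curves is often disconnected. Witten's
conjecture, proved by Faber, Shadrin and Zvonkine, computes only the sum
of the intersection numbers over its components. We compute the
intersection numbers on each component, for every $r$, every genus and
every type.

When $r$ is even, the even and the odd spin curves contribute one half of
the sum and one half of the difference of the logarithms of two
tau-functions. One belongs to the Gelfand--Dikii hierarchy $A_{r-1}$, and
the other to the Drinfeld--Sokolov hierarchy $D_{r/2+1}$. This follows
from an identity of cohomology classes on the stack of stable curves. For
$r=4$ it shows that the push-forward of Witten's class always vanishes on
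one of the two parities.

In genus one the components are indexed by modular curves, and we give the
potential of each in closed form. In every genus the push-forward of
Witten's class from each component is tautological.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An $r$-spin curve of type $\bm=(m_1,\dots,m_n)$ is a pointed curve with an
$r$th root of $\omega(-\sum m_ip_i)$. Jarvis \cite{jarvis} constructed a
smooth compactification $\Sgn$ of the stack of these objects and found its
irreducible components. In genus at least two there are two components if
$r$ and all the $m_i$ are even, and one otherwise. In genus one there is a
component for each divisor of $\gcd(r,m_1,\dots,m_n)$.

The main reason for constructing the stack was a conjecture of Witten
\cite{witten}. It asserts that the integrals of $\psi$ classes against a
certain class $c$ on $\Sgn$ are the coefficients of the logarithm of a
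tau-function of the $r$th Gelfand--Dikii hierarchy. It was proved in genus
zero in \cite{jkv} and in general in \cite{fsz}. The conjecture concerns
integrals over the whole stack, and does not say how they are divided
among the components. They are not divided in proportion to the degrees of
the components, and the parts can have opposite signs.

Our purpose is to determine this division. The answer involves a second
integrable hierarchy, of type $D$.

\subsection{Overview of the Results}

\subsubsection{Even and Odd Spin Curves}

Let $r\ge4$ and all the $m_i$ be even. Write $W^+_{g,n}$ and $W^-_{g,n}$
for the normalized push-forwards of $c$ to $\Mbar_{g,n}$ from the even and
the odd spin curves. Theorem~\ref{parity} states that
$$W^{\pm}_{g,n}=\tfrac12\bigl(\Omega^{A}_{g,n}\pm\Omega^{D}_{g,n}\bigr),$$
where $\Omega^A$ and $\Omega^D$ are the cohomological field theories of
the Frobenius manifolds $A_{r-1}$ and $D_{r/2+1}$, in an explicit
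normalization. The potentials of the even and the odd spin curves are
therefore
$$F^\pm=\tfrac12\bigl(\log Z^A\pm\log Z^D\bigr),$$
for tau-functions $Z^A$ and $Z^D$ of the two hierarchies
(Corollary~\ref{tau}).

The coincidence $D_3=A_3$ has a geometric consequence. For $r=4$ the whole
push-forward of $c$ comes from the spin curves whose parity is that of the
complex degree of $c$ (Corollary~\ref{four}).

\subsubsection{Genus One}

Let $\ell>1$ divide $r$ and all the $m_i$. A spin curve of genus one then
determines an $\ell$-torsion point of the Jacobian. Theorem~\ref{genusone}
gives the potential of the locus where this point has order $d$. It is a
combination of the logarithms of two determinants of genus-zero
correlators.

The difficulty lies at the nodes where the root is locally free. Their
contributions cancel on the whole stack, but need not cancel on a single
component. We avoid them by mapping the locus to the modular curve
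$X_1(d)$ and moving the Hodge class to one well-chosen cusp. The resulting
formula, with $\ell=d=2$, also identifies the Frobenius manifold in
Theorem~\ref{parity}. For this reason genus one is treated first, in
Section~\ref{sec:one}, and parity in Section~\ref{sec:parity}.

\subsubsection{Relation to Earlier Work}

The closest earlier work is that of Fan, Jarvis and Ruan \cite{fjr}. They
attach a field theory to a quasi-homogeneous singularity with a group of
symmetries, and prove that the theory of $x^{r/2}y+y^2$ is governed by the
$D_{r/2+1}$ hierarchy. Completing the square turns this polynomial into
$x^r+y^2$, which is the one we use. Thus the appearance of type $D$ for
this singularity is their discovery.

It is also known that the $2$-spin class is the sign of a
theta-characteristic \cite{witten,jkv}. This sign was combined with
Chiodo's classes in \cite{gkl} to study spin Hurwitz numbers. The relation
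between the Frobenius manifolds of types $A$, $B$ and $D$ goes back to
Zuber \cite{zuber}. Our method of solving the genus-one recursion is that
of Dijkgraaf and Witten \cite{dw}.

What we add is the computation on individual components: the parity
formula with its exact normalization, the vanishing for $r=4$, and the
formulas in genus one. These results refine Witten's conjecture and do not
give a new proof of it. In genus at least two they rest on the
construction of \cite{fjr} and on Teleman's classification \cite{teleman}.
They determine the push-forward of $c$ from a component, or its descendant
integrals in genus one, but not the class $c$ itself on $\Sgn$.

\subsection{Conventions and Notation}

We work over $\C$, and assume $2g-2+n>0$. Types satisfy $0\le m_i\le r-2$
and $\sum m_i\equiv 2g-2\pmod r$. Nothing is lost by omitting the value
$r-1$, since in that case the stack is irreducible. For $0\le a\le r-2$ we
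put $a^*=r-2-a$.

The forgetful morphism is $p:\Sgn\to\Mbar_{g,n}$. The classes $\psi_i$ and
$\lambda=\lambda_1$ are those of $\Mbar_{g,n}$. We write $\ce$ for the
universal $r$th root, and $\ce_\ell$ for the $\ell$th root in Jarvis's net
of roots. A node is \emph{Ramond} if $\ce$ is locally free there. At any
other node, $\ce$ is the direct image of a root on the normalization, of
types $a$ and $a^*$ at the two branches.

\section{Witten's Class on a Component}

\subsection{Background}

\subsubsection{The Components}

Suppose that $\ell$ divides $r$ and every $m_i$. Then $\ce_\ell$ is an
$\ell$th root of $\omega$. On a smooth curve with $r$th root $\cl$ it is
$$\ce_\ell=\cl^{\otimes r/\ell}\Bigl(\sum\frac{m_i}{\ell}\,p_i\Bigr).$$

\begin{fact}[{\cite[\S3.3]{jarvis}}]\label{components}
The stack $\Sgn$ is smooth and proper, and $p$ is finite on coarse spaces.
\begin{enumerate}
\item If $g=1$ and $\ell=\gcd(r,m_1,\dots,m_n)$, the components are
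indexed by the order of $\ce_\ell$ in the Jacobian.
\item If $g\ge2$ and $r,m_1,\dots,m_n$ are even, there are two components,
indexed by the parity of $h^0(\ce_2)$.
\item In all other cases the stack is irreducible.
\end{enumerate}
\end{fact}

\subsubsection{Witten's Class}

The class $c\in H^{2D}(\Sgn,\Q)$ has complex degree
$$D=\frac{(r-2)(g-1)+\sum m_i}{r}.$$
It is constructed in \cite{pv,chiodo-k,cll}, and the constructions agree
\cite{cll}.

\begin{fact}[\cite{jkv,pv,pol,chiodo-k}]\label{class}
The class $c$ has the following properties.
\begin{enumerate}
\item On a component where $H^0(\ce)$ vanishes on every fibre, $c$ is the
top Chern class of $(R^1\pi_*\ce)^\vee$.
\item On the normalization of a boundary divisor whose node is not Ramond,
$c$ is pulled back from the stack of spin structures on the normalized
curve. For a separating node, the class on that stack is the product of
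the classes of the two sides.
\item For $r=2$ and $\bm=\mathbf 0$ we have $c=(-1)^{h^0(\ce)}$.
\item The classes $W_{g,n}(\bm)=r^{1-g}p_*c$ form a cohomological field
theory with basis $e_0,\dots,e_{r-2}$, unit $e_0$, and metric
$\eta(e_a,e_b)=\delta_{a^*b}$.
\end{enumerate}
\end{fact}

Let $\Phi(t^0,\dots,t^{r-2})$ be the genus-zero primary potential of $W$.
It is a polynomial of weight $2r+2$ when $t^m$ has weight $r-m$. It
defines the Frobenius manifold $A_{r-1}$ \cite{witten,jkv}, which we use
in the following form \cite{dubrovin}. There is a polynomial
$$P_t(x)=\gamma x^r+\sum_{m=0}^{r-2}s_m(t)x^m,\qquad \gamma\in\C^*,$$
of weight $r$ when $x$ has weight one, such that $t\mapsto s(t)$ is
invertible. The map $e_a\mapsto\partial P_t/\partial t^a$ identifies the
Frobenius algebra at $t$ with $\C[x]/(P_t')$.

Suppose that $\ell$ divides $r$, and that $t^m=0$ whenever $\ell\nmid m$.
By homogeneity, $P_t$ is then a polynomial in $x^\ell$, and the image of
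$e_a$ involves only exponents congruent to $a$ modulo $\ell$.

\subsubsection{Homogeneous Field Theories}

We call a cohomological field theory $\Omega$ with unit \emph{homogeneous}
if it has a basis of vectors $e$, with charges $0\le q(e)<1$, such that
$\Omega_{g,n}(e_1,\dots,e_n)$ has complex degree
$$\frac{r-2}{r}(g-1)+\sum q(e_i).$$
Its primary potential is then a polynomial. The theory $W$ is homogeneous,
with $q(e_m)=m/r$.

\begin{fact}[Teleman {\cite[Theorem 1]{teleman}}]\label{teleman}
Suppose that the Frobenius manifold of a homogeneous theory is generically
semisimple. Then the theory is determined by its primary potential and its
charges, through Givental's formula. In particular its classes are
tautological.
\end{fact}

Teleman's theorem applies to the theory shifted to a semisimple point.
Since the charges are less than one, each shifted class is a finite sum,
and the original class is its part of top degree. See \cite{ppz} for this
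argument.

\subsection{Restriction to the Boundary}

\begin{defn}
Let $S$ be a union of components of $\Sgn$. We put
$$W^S=r^{1-g}p_*(c|_S),\qquad
\av(S)=\frac{p_*(c|_S)}{\deg(S/\Mbar_{g,n})}.$$
We write $\nu(S)$ for the number of roots on a fixed smooth curve that
belong to $S$.
\end{defn}

Each root has $r$ automorphisms, so $S$ has degree $\nu(S)/r$. Hence
$$W^S=r^{-g}\,\nu(S)\,\av(S).$$
The average $\av(S)$ does not change if $S$ is replaced by a finite cover
or a gerbe of constant degree. This lets us count roots on smooth curves
instead of computing ramification indices.

Let $\xi:B\to\Mbar_{g,n}$ be the gluing morphism of a boundary divisor.
Let $Z$ be the sum of some of the components of the divisor $p^*\xi_*[B]$,
taken with their multiplicities, and suppose that none of them is Ramond.
Fix a smooth curve $C$ close to the image of a general point of $B$. Let
$R(Z)$ be the set of roots on $C$ which tend to $Z$ as $C$ degenerates. By
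normalizing the limit, each $\cl\in R(Z)$ determines a component $S(\cl)$
of a stack of spin structures over $B$.

\begin{lemma}\label{boundary}
For every $\alpha\in H^*(\Mbar_{g,n})$,
$$\int_Z c\cdot p^*\alpha
=\frac1r\sum_{\cl\in R(Z)}\int_B\av(S(\cl))\cdot\xi^*\alpha .$$
\end{lemma}

\begin{proof}
The morphism $p$ is flat, because it is quasi-finite between smooth stacks
of equal dimension. So $p^*\xi_*[B]$ is the image of the fundamental cycle
$\sum\mu_j[Z_j]$ of $\Sgn\times_{\Mbar_{g,n}}B$. By flatness again,
$\mu_j\deg(Z_j/B)$ is $1/r$ times the number of roots on $C$ that tend to
$Z_j$.

If $Z_j$ maps into $Z$, it is a finite cover of a component $S_j$ of a
stack of spin structures over $B$. By Fact~\ref{class}(2), the
push-forward of $c|_{Z_j}$ to $B$ is $\deg(Z_j/B)\av(S_j)$. Summing over
these $j$ gives the formula.
\end{proof}

\section{The Components in Genus One}\label{sec:one}

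Throughout this section $\ell>1$ is a divisor of $r$, we put $k=r/\ell$,
and all types in genus one are divisible by $\ell$. For $d\mid\ell$ let
$S_d\subset\Sbar^{1/r,\bm}_{1,n}$ be the union of the components on whose
smooth curves $\ce_\ell$ has order $d$. By Fact~\ref{components}, every
component of a reducible stack in genus one is of this form, with
$\ell=\gcd(r,m_1,\dots,m_n)$.

We write $W^{(d)}_{1,n}(\bm)=W^{S_d}$. The number of points of order $d$
on an elliptic curve is
$$J_2(d)=d^2\prod_{q\mid d,\ q\text{ prime}}(1-q^{-2}).$$
Each of them arises from $k^2$ roots, so $\nu(S_d)=k^2J_2(d)$.

\subsection{The Potentials}

Let $t^{i,m}$ be the variable attached to the insertion $\tau_{i,m}$, that
is, to a point of type $m$ carrying the class $\psi^i$. Let $F_g$ be the
genus-$g$ descendant potential of $W$. Double brackets denote derivatives
of $F_0$. Let $T_\ell$ be the locus where $t^{i,m}=0$ for all $m$ not
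divisible by $\ell$. On $T_\ell$ we define
$$F_1^{(d)}=\sum_{n\ge1}\frac1{n!}\sum_{i_j,m_j}
t^{i_1,m_1}\cdots t^{i_n,m_n}
\int_{\Mbar_{1,n}}W^{(d)}_{1,n}(\bm)\,\psi_1^{i_1}\cdots\psi_n^{i_n}.$$

Consider the matrix
$$\Delta_a^b=\corr{\tau_{0,0}\,\tau_{0,a}\,\tau_{0,b^*}},
\qquad 0\le a,b\le r-2.$$
In genus zero the types add up to $-2$ modulo $r$. So on $T_\ell$ the
entry $\Delta_a^b$ vanishes unless $a\equiv b\pmod\ell$. Let
$\Delta_{[j]}$ be the block with $a\equiv b\equiv j\pmod\ell$. An empty
block has determinant one.

\begin{theorem}\label{genusone}
On $T_\ell$ we have
$$F_1^{(d)}=\frac{J_2(d)}{24\,\ell}\log\det\Delta_{[0]}
\qquad\text{for } d>1,$$
and
$$F_1^{(1)}=\frac1{24}\log\det\Delta_{[-1]}
-\frac{\ell-1}{24\,\ell}\log\det\Delta_{[0]}.$$
\end{theorem}

The proof starts from the standard relation
\begin{equation}\label{psi}
\psi_1=\lambda+\sum_{1\in I,\ |I|\ge2}\delta_I
\end{equation}
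on $\Mbar_{1,n}$, where $\delta_I$ is the divisor of curves with a
rational tail carrying the points of $I$. We evaluate the two kinds of
terms separately.

\subsection{The Boundary Terms}

\subsubsection{Rational Tails}

\begin{lemma}\label{tail}
Let $\xi:B\to\Mbar_{1,n}$ be the gluing morphism of $\delta_I$, and let
$b$ be the least non-negative residue of $\sum_{i\in I}m_i$ modulo $r$.
For every class $\alpha$,
$$\int W^{(d)}_{1,n}(\bm)\,\delta_I\,\alpha
=\int_B\bigl(W_0(\bm_I,b^*)\times W_1^{(d)}(b,\bm_{I^c})\bigr)\,
\xi^*\alpha .$$
\end{lemma}

\begin{proof}
The type of the node on the genus-one side is $b$. It is divisible by
$\ell$, so it is not $r-1$, and the node is not Ramond.

The limit curve has compact type. Hence the roots on a nearby smooth curve
correspond bijectively to the roots of type $(b,\bm_{I^c})$ on the
genus-one side. The bundle $\ce_\ell$ specializes to the corresponding
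bundle on that side. Its order is preserved, since the $\ell$-torsion of
the relative Jacobian is \'etale over the base. Now apply
Lemma~\ref{boundary}.
\end{proof}

\subsubsection{The Hodge Class}

\begin{lemma}\label{cusp}
Let $d>1$, and let $\xi:\Mbar_{0,n+2}\to\Mbar_{1,n}$ be the gluing
morphism. For every class $\alpha$,
$$\int W^{(d)}_{1,n}(\bm)\,\lambda\,\alpha
=\frac{J_2(d)}{24\,\ell}
\sum_{a+1\equiv \ell/d\ (\mathrm{mod}\ \ell)}
\int_{\Mbar_{0,n+2}}W_{0,n+2}(\bm,a,a^*)\,\xi^*\alpha .$$
\end{lemma}

\begin{proof}
Put $B=\Mbar_{0,n+2}$. Let $j:\Mbar_{1,n}\to\mathbb P^1$ be the
$j$-invariant, so that
$$j^*[\infty]=\xi_*[B]=24\lambda.$$
On smooth curves, the pair consisting of the Jacobian and $\ce_\ell$ lifts
$j\circ p$ through the finite map $h:X_1(d)\to\mathbb P^1$. Since $S_d$ is
normal, this lift extends to a morphism $f:S_d\to X_1(d)$.

Let $y$ be any cusp, let $e_y$ be the ramification index of $h$ at $y$,
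and put $Z=f^*(e_y\,y)$. This divisor is a sum of components of
$p^*\xi_*[B]$ with their multiplicities. The curve $X_1(d)$ is connected,
so its second cohomology has dimension one. Therefore
\begin{equation}\label{move}
[Z]=\frac{e_y}{\deg h}\,24\lambda\quad\text{in }H^2(S_d,\Q).
\end{equation}
On a general curve $C$, the roots in $S_d$ are evenly distributed over the
fibre of $h$. Hence
\begin{equation}\label{share}
\frac{e_y}{\deg h}=\frac{|R(Z)|}{\nu(S_d)}.
\end{equation}

We now choose the cusp. Let $C$ be close to an irreducible nodal curve,
with vanishing cycle $\sigma$. For a root $\cl$ on $C$, let
$a(\cl)\in\Z/r$ be the type of its limit at the first branch, with
$a(\cl)=-1$ for a Ramond limit. Tensoring $\cl$ with the torsion bundle of
a class in $H^1(C,\Z/r)$ adds to $a(\cl)$ the value of that class on
$\sigma$, for a suitable orientation of $\sigma$. This is clear in the
language of twisted curves \cite{aj}, where $a(\cl)+1$ is the character of
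the stabilizer of the node.

The same rule holds for $\ell$th roots of $\omega$, and the trivial root
has a locally free limit. So the class of $\ce_\ell$ in $H^1(C,\Z/\ell)$
takes the value $a(\cl)+1$ on $\sigma$.

The classes of order $d$ with value $\pm\ell/d$ on $\sigma$ form one orbit
of the group generated by $-1$ and the Dehn twist about $\sigma$. Let $y$
be the corresponding cusp. Every $\cl\in R(Z)$ then satisfies
$$a(\cl)+1\equiv\pm\ell/d\not\equiv0\pmod\ell .$$
Thus no component of $Z$ is Ramond. Lemma~\ref{boundary}, together with
\eqref{move} and \eqref{share}, gives
$$24\int W^{(d)}_{1,n}(\bm)\,\lambda\,\alpha
=\frac{\nu(S_d)}{r}\cdot\frac1{|R(Z)|}\sum_{\cl\in R(Z)}
\int_BW_{0,n+2}\bigl(\bm,a(\cl),a(\cl)^*\bigr)\,\xi^*\alpha .$$

The group $\ell H^1(C,\Z/r)$ acts on $R(Z)$, since it does not change
$\ce_\ell$. It shifts $a(\cl)$ by arbitrary multiples of $\ell$.
Exchanging the two branches replaces $a+1$ by its negative and leaves the
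integral unchanged. So the mean over $R(Z)$ equals the mean over the $k$
values of $a$ with $a+1\equiv\ell/d\pmod\ell$. Finally,
$\nu(S_d)/(rk)=J_2(d)/\ell$.
\end{proof}

\subsection{Solution of the Recursion}

\begin{proof}[Proof of Theorem~\ref{genusone}]
Following \cite{dw}, introduce the vector fields
$$X_{i,m}=\frac{\partial}{\partial t^{i+1,m}}
-\sum_b\corr{\tau_{i,m}\,\tau_{0,b^*}}\frac{\partial}{\partial t^{0,b}}$$
and the matrices
$$(K_{i,m})_a^b=\corr{\tau_{i,m}\,\tau_{0,a}\,\tau_{0,b^*}}.$$
If $\ell\mid m$, then $X_{i,m}$ is tangent to $T_\ell$, and $K_{i,m}$ is
block diagonal on $T_\ell$.

A power series on $T_\ell$ is determined by its derivatives along these
fields and by its restriction to the small phase space, where $t^{i,m}=0$
for $i>0$. This follows by induction on the total descendant degree of a
monomial. The same statement holds on the whole phase space.

Let $d>1$. By \eqref{psi} and Lemmas~\ref{tail} and~\ref{cusp},
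$$X_{i,m}F_1^{(d)}=\frac{J_2(d)}{24\,\ell}\,
\tr\,(K_{i,m})_{[\ell/d-1]}.$$
Moreover $F_1^{(d)}$ vanishes on the small phase space, because
$D=\sum m_i/r$ is less than $n$.

The genus-zero topological recursion relation says that $X_{i,m}$
annihilates every second derivative of $F_0$. Apply this to
$v^b=\corr{\tau_{0,0}\,\tau_{0,b^*}}$ and differentiate with respect to
$t^{0,a}$. The result is $X_{i,m}\Delta=K_{i,m}\Delta$. On $T_\ell$ we
obtain
$$X_{i,m}\log\det\Delta_{[j]}=\tr\,(K_{i,m})_{[j]}.$$
On the small phase space $\Delta$ is the identity. It follows that
\begin{equation}\label{block}
F_1^{(d)}=\frac{J_2(d)}{24\,\ell}\log\det\Delta_{[\ell/d-1]}.
\end{equation}
The same argument, with the gluing axioms of $W$ in place of the two
lemmas, gives the known formula $F_1=\frac1{24}\log\det\Delta$.

It remains to compare the blocks. The functions
$\corr{\tau_{0,a}\tau_{0,b}}$ and $(\partial_a\partial_b\Phi)(v)$ are
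annihilated by all the $X_{i,m}$ and agree on the small phase space, so
they are equal. Differentiating with respect to $t^{0,0}$ shows that
$\Delta$ is the matrix of multiplication by $\partial v/\partial t^{0,0}$
in the algebra $\C[x]/(P_v')$.

On $T_\ell$ we have $v^b=0$ unless $\ell\mid b$. So this multiplier is a
polynomial in $z=x^\ell$, and $P_v'=x^{\ell-1}Q(z)$ for some polynomial
$Q$. For $0\le j\le\ell-2$, the part of $\C[x]/(P_v')$ with exponents
congruent to $j$ is isomorphic to $\C[z]/(zQ)$ as a $\C[z]$-module. Hence
$\det\Delta_{[j]}=\det\Delta_{[0]}$ for all these $j$. With
\eqref{block}, this proves the first formula.

The second follows from $F_1^{(1)}=F_1-\sum_{d>1}F_1^{(d)}$ and
$\sum_{d\mid\ell}J_2(d)=\ell^2$.
\end{proof}

The components with $d>1$ are also simple at the level of classes.

\begin{proposition}\label{concave}
If $d>1$, then $H^0(\ce)=0$ on every fibre over $S_d$. The classes
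$W^{(d)}_{1,n}(\bm)$ are tautological for all $d$.
\end{proposition}

\begin{proof}
A stable curve of genus one consists of a core, which is smooth or a cycle
of rational curves, with rational trees attached. As in Lemma~\ref{tail},
no separating node is Ramond. So sections can be studied separately on the
core and on each of the remaining components. On the latter the root has
negative degree.

The dualizing sheaf of the core is trivial. Normalize those nodes of the
core that are not Ramond. The root becomes a line bundle of degree at most
zero on every component. The degree is negative on any component that
contains a normalized node of the core or a point of positive type.

A nonzero section of such a bundle on a connected curve vanishes nowhere.
So if there is a nonzero section, then all nodes of the core are Ramond,
all types on it are zero, and $\ce$ is trivial on it. Then $\ce_\ell$ is
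trivial on the core. It is also trivial on nearby smooth curves, because
the $\ell$-torsion of the relative generalized Jacobian is unramified over
the base. This means that $d=1$.

For $d>1$ the class $c$ is therefore a Chern class of $R^1\pi_*\ce$, up to
sign. Chiodo's formula \cite{chiodo-grr} expresses it through components
of boundary strata decorated with $\kappa$ and $\psi$ classes. Each such
term has a tautological push-forward. The case $d=1$ follows by
subtraction from $W_{1,n}$, which is tautological by Fact~\ref{teleman}.
\end{proof}

\section{Even and Odd Spin Curves}\label{sec:parity}

In this section $r\ge4$ is even. If all the $m_i$ are even, let $S^+$ and
$S^-$ be the open and closed substacks of $\Sgn$ where $h^0(\ce_2)$ is
even and odd, respectively. We write $W^\pm_{g,n}(\bm)=W^{S^\pm}$.

\subsection{The Parity Formula}

Let $\Phi^{ev}(t^0,t^2,\dots,t^{r-2})$ be the restriction of $\Phi$ to the
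locus where the variables of odd index vanish. On the same locus put
$$u(t)=\sum_{a=0}^{r-2}(-1)^a
\frac{\partial^2\Phi}{\partial t^a\,\partial t^{a^*}}.$$
Adjoin to $e_0,e_2,\dots,e_{r-2}$ an orthogonal vector $\beta$, of norm
one and charge $(r-2)/2r$. With $s$ as the corresponding coordinate,
define
$$\Phi^D(t,s)=\Phi^{ev}(t)+\tfrac12\,u(t)\,s^2 .$$

\begin{theorem}\label{parity}
The polynomial $\Phi^D$ is the potential of a Frobenius manifold of
Coxeter type $D_{r/2+1}$, where $D_3=A_3$. There is a unique homogeneous
cohomological field theory $\Omega^D$ with this potential. Put
$\Omega^A=W$. Then for all $g$, all $n$ and all even types $\bm$,
$$W^\pm_{g,n}(\bm)=\tfrac12\bigl(\Omega^A_{g,n}(\bm)\pm
\Omega^D_{g,n}(\bm)\bigr)\quad\text{in }H^{2D}(\Mbar_{g,n}).$$
\end{theorem}

Since $W^++W^-=W$, the point is to identify $W^+-W^-$. We first embed
these classes in a field theory, and then compute its potential.

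\subsubsection{The Signed Theory}

We recall what is needed from the theory of Fan, Jarvis and Ruan. Let $V$
be a nondegenerate quasi-homogeneous polynomial with weights
$q_j\le\frac12$. Let $J$ be the diagonal matrix with entries
$e^{2\pi iq_j}$, and let $G=\langle J\rangle$. An element of $G$ is
\emph{narrow} if it fixes only the origin.

\begin{fact}[{\cite[\S2.3 and Theorems 4.1.8, 4.2.2]{fjr}}]\label{fjrw}
There is a cohomological field theory $\Lambda$ with unit that has the
following properties.
\begin{enumerate}
\item Its state space is $\bigoplus_{\gamma\in G}H_\gamma$. Here
$H_\gamma$ is the $G$-invariant part of the Jacobian module of top forms
of $V$ on the fixed space of $\gamma$. For narrow $\gamma$ it has a
canonical generator, which pairs to one with that of $H_{\gamma^{-1}}$.
The generator of $H_J$ is the unit.
\item Let $\gamma$ have eigenvalues $e^{2\pi i\theta_j}$, with
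$0\le\theta_j<1$, and a fixed space of dimension $N_\gamma$. Then
$H_\gamma$ has charge $N_\gamma/2+\sum(\theta_j-q_j)$. The degree of a
class is the sum of the charges of its insertions plus
$(g-1)\sum(1-2q_j)$.
\item A class with insertions from $H_{\gamma_1},\dots,H_{\gamma_n}$
vanishes unless $\prod\gamma_i=J^{2g-2+n}$.
\item For narrow insertions, the class is $|G|^g$ times the average of a
virtual class on the stack of $(V,G)$-curves. This virtual class is pulled
back from the stack for the maximal diagonal group. On the latter stack it
is multiplicative for sums of polynomials in disjoint variables.
\end{enumerate}
\end{fact}

For $V=x^r$ and $\gamma_i=J^{m_i+1}$ the virtual class is $c$, with the
sign convention of Fact~\ref{class}(1). This is the comparison theorem of
\cite{cll}.

\begin{lemma}\label{signed}
There is a homogeneous cohomological field theory $\Lambda$, with basis
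$e_0,e_2,\dots,e_{r-2},\beta$ and with the metric and charges given above,
such that
$$\Lambda_{g,n}(e_{m_1},\dots,e_{m_n})=W^+_{g,n}(\bm)-W^-_{g,n}(\bm).$$
Its classes vanish when the number of insertions $\beta$ is odd.
\end{lemma}

\begin{proof}
Take $V=x^r+y^2$. Then $J=(\zeta,-1)$ with $\zeta=e^{2\pi i/r}$, and $G$
has order $r$. Also $\sum(1-2q_j)=(r-2)/r$. There are three kinds of
sectors.
\begin{itemize}
\item For even $m$ the element $J^{m+1}$ is narrow. It contributes a
vector $e_m$ of charge $m/r$.
\item A nontrivial even power of $J$ fixes the $y$-axis. The form $dy$ is
not invariant, so this sector is zero.
\item In the identity sector $J$ multiplies $x^a\,dx\wedge dy$ by
$-\zeta^{a+1}$, for $0\le a\le r-2$. The only invariant form has
$a=r/2-1$, and its charge is $(r-2)/2r$. We take for $\beta$ a multiple of
norm one.
\end{itemize}
The $e_m$ lie in sectors given by odd powers of $J$, and $\beta$ in a
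sector given by an even power. Since $r$ is even, Fact~\ref{fjrw}(3) gives
the last assertion of the lemma.

A $(V,G)$-curve carries orbifold line bundles $L_x$ and $L_y$, with
$L_x^{\otimes r}\cong\omega_{\log}$ and $L_y\cong L_x^{\otimes r/2}$. In
the sectors $J^{m_i+1}$ it is thus an $r$-spin curve of type $\bm$
\cite{aj}. The direct images of $L_x$ and $L_y$ on the underlying curve
are $\ce$ and $\ce_2$.

By Fact~\ref{fjrw}(4), the virtual class is the product of the $r$-spin
class of $\ce$ and the $2$-spin class of $\ce_2$. By Fact~\ref{class}(3)
this product is $(-1)^{h^0(\ce_2)}c$. Since $p$ has degree $r^{2g-1}$,
$$\Lambda_{g,n}(e_{m_1},\dots,e_{m_n})
=r^{1-g}p_*\bigl((-1)^{h^0(\ce_2)}c\bigr),$$
as required.
\end{proof}

\subsubsection{Its Frobenius Manifold}

The insertions $\beta$ are not narrow, and we do not compute them from
their definition. We read them off from genus one instead.

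\begin{lemma}\label{potential}
The primary potential of $\Lambda$ is $\Phi^D$.
\end{lemma}

\begin{proof}
Call the potential $\Psi(t,s)$. It has weight $2r+2$, where $s$ has weight
$r/2+1$. It is even in $s$ by Lemma~\ref{signed}, and $s^4$ already has
weight $2r+4$. In genus zero every theta-characteristic is even, so
$\Psi(t,0)=\Phi^{ev}(t)$. Hence
$$\Psi=\Phi^{ev}+\tfrac12\,w(t)\,s^2$$
for a polynomial $w$ of weight $r$. The polynomial $u$ also has weight
$r$, so neither has a constant term.

Fix an even type $\bm$ with $n\ge1$. Let $E$ and $O$ be the sums of the
integrals $\int W_{0,n+2}(\bm,a,a^*)$ over even $a$ and over odd $a$. Put
$Y=\int\Lambda_{0,n+2}(\bm,\beta,\beta)$. The derivatives of $u$ and $w$
at the origin in the directions $\bm$ are $E-O$ and $Y$. We must show that
they are equal.

In genus one, $S^+$ is the locus where $\ce_2$ has order two.
Lemma~\ref{cusp}, with $\ell=d=2$ and $\alpha=1$, gives
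$$24\int\lambda\,W^+_{1,n}(\bm)=\tfrac32E.$$
Since $24\lambda=\xi_*[\Mbar_{0,n+2}]$, the gluing axioms for $W$ and for
$\Lambda$ give
$$24\int\lambda\,(W^+_{1,n}+W^-_{1,n})(\bm)=E+O,\qquad
24\int\lambda\,(W^+_{1,n}-W^-_{1,n})(\bm)=E+Y.$$
Adding these two equations, we find $3E=2E+O+Y$. Thus $Y=E-O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{parity}]
By Lemma~\ref{potential}, $\Phi^D$ defines a Frobenius manifold. We claim
that it is semisimple at a general point $(t,0)$.

The algebra at this point is $A\oplus\C\beta$, where $A$ is the even part
of $\C[x]/(P_t')$. A general even polynomial has simple critical points,
so $A$ is semisimple. From the shape of $\Phi^D$ we see that
$\varphi\cdot\beta=\chi(\varphi)\beta$ for $\varphi\in A$, where $\chi$ is
linear, and that $\beta^2\in A$. By associativity $\chi$ is a character.
Let $\varepsilon$ be the corresponding primitive idempotent.

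The equation $\eta(\beta^2,\varphi)=\chi(\varphi)$ shows that
$\beta^2=\varepsilon/\eta(\varepsilon,\varepsilon)$. So $\varepsilon$ and
$\beta$ span a factor isomorphic to $\C\times\C$. The remaining factors
are factors of $A$. This proves the claim.

We now use a theorem of Hertling \cite[Theorem 5.25]{hertling}. It says
that a generically semisimple Frobenius manifold whose flat coordinates
have positive weights is a product of Frobenius manifolds of irreducible
finite Coxeter groups, all with the same Coxeter number. Here that number
is $r$, and the degrees are
$$2,\ 4,\ \dots,\ r,\quad r/2+1.$$
The degree $r$ occurs once, so there is a single factor. The irreducible
Coxeter group with these degrees is $D_{r/2+1}$.

The theory $\Lambda$ is homogeneous and has potential $\Phi^D$. By
Fact~\ref{teleman} it is the only such theory. Hence
$W^+-W^-=\Omega^D$ on even types, and the formula follows.
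\end{proof}

\subsection{Consequences}

\subsubsection{The Two Hierarchies}

Let $Z^A$ and $Z^D$ be the total descendant potentials of $\Omega^A$ and
$\Omega^D$. By Fact~\ref{teleman} they are Givental's potentials of the
singularities $A_{r-1}$ and $D_{r/2+1}$. After the usual rescaling of the
times, they are tau-functions of the Drinfeld--Sokolov hierarchies of
these types \cite{fsz,gm,fgm,wu}. They also satisfy the constraints of the
corresponding $W$-algebras \cite{bm}. Formulas for their coefficients can
be found in \cite{bdy,dyz}.

Let $F^\pm=\sum_g\hbar^{g-1}F_g^\pm$ be the descendant potentials of the
classes $W^\pm$. Integrating Theorem~\ref{parity} gives Witten's
conjecture for each parity.

\begin{corollary}\label{tau}
Set the variables of odd type equal to zero in $Z^A$, and the variables
attached to $\beta$ equal to zero in $Z^D$. Then
$$\exp(2F^+)=Z^AZ^D,\qquad\exp(2F^-)=Z^A/Z^D.$$
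\end{corollary}

\begin{nb}
By a theorem of Liu, Ruan and Zhang \cite{lrz}, these restrictions of
$Z^A$ and $Z^D$ are tau-functions of the Drinfeld--Sokolov hierarchies of
types $C_{r/2}$ and $B_{r/2}$. Changing the sign of the odd component thus
exchanges two Langlands dual types.
\end{nb}

\begin{corollary}
For every $r\ge2$ and every irreducible component $S$ of $\Sgn$, the class
$W^S$ is tautological.
\end{corollary}

\begin{proof}
For $r=2$ the class has degree zero. If the stack is irreducible, apply
Fact~\ref{teleman} to $W$. If $g=1$, apply Proposition~\ref{concave}. In
the remaining case $S=S^\pm$, and Theorem~\ref{parity} and
Fact~\ref{teleman} apply.
\end{proof}

\subsubsection{The Case $r=4$}

\begin{corollary}\label{four}
Let $r=4$, and let all the $m_i$ be even. If $D$ is even, then
$W^-_{g,n}(\bm)=0$. If $D$ is odd, then $W^+_{g,n}(\bm)=0$.
\end{corollary}

\begin{proof}
Write $t_0,t_1,t_2$ for the coordinates. The $4$-spin potential is
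\cite{witten,ppz}
$$\Phi=\tfrac12t_0^2t_2+\tfrac12t_0t_1^2+\tfrac1{16}t_1^2t_2^2
+\tfrac1{960}t_2^5 .$$
So $u=t_0-t_2^2/8$, and
$$\Phi^D=\tfrac12t_0^2t_2+\tfrac12t_0s^2-\tfrac1{16}s^2t_2^2
+\tfrac1{960}t_2^5 .$$
Multiplication by $(-1)^i$ on $H^{2i}$ commutes with pull-backs and
products. Hence the classes $(-1)^DW_{g,n}(\bm)$ form a homogeneous field
theory. In genus zero this sign changes only the quartic term of the
potential. The new potential is therefore $\Phi^D$, with $s=t_1$. By
uniqueness $\Omega^D=(-1)^DW$, and Theorem~\ref{parity} gives the result.
\end{proof}

\begin{example}
The first case with $D$ odd can be checked directly. Take $r=4$, $g=1$ and
$\bm=(2,2)$, so that $D=1$. The root has no sections over $S^+$, by
Proposition~\ref{concave}.

Let $B_2$ be the second Bernoulli polynomial. Chiodo's formula and the
relation $12\lambda=\kappa_1-\sum\psi_i+\delta=\delta_{irr}$ give
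$$W^+_{1,2}(2,2)=\frac18\sum_{\cl}B_2\Bigl(\frac{a(\cl)+1}{4}\Bigr)\,
\delta_{irr}.$$
The sum runs over the twelve even roots on a curve close to
$\delta_{irr}$, with $0\le a(\cl)+1\le3$. The index $a(\cl)+1$ is odd for
eight of them, equal to $0$ for two, and equal to $2$ for two. The sum is
$$-\frac8{48}+\frac26-\frac2{12}=0,$$
in agreement with Corollary~\ref{four}.
\end{example}

\begin{nb}
For $r=2$ the answer is elementary. There are $2^{g-1}(2^g\pm1)$
theta-characteristics of the two parities, so Fact~\ref{class}(3) gives
$W^\pm_{g,n}=\frac12(1\pm2^g)$. This is the formula of
Theorem~\ref{parity} with $D_2=A_1\times A_1$.
\end{nb}

\begin{thebibliography}{99}

\bibitem{aj} D.~Abramovich and T.~J. Jarvis, \emph{Moduli of twisted spin
curves}, Proc. Amer. Math. Soc. \textbf{131} (2003).

\bibitem{bm} B.~Bakalov and T.~Milanov, \emph{$W$-constraints for the
total descendant potential of a simple singularity}, Compos. Math.
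\textbf{149} (2013).

\bibitem{bdy} M.~Bertola, B.~Dubrovin, and D.~Yang, \emph{Simple Lie
algebras, Drinfeld--Sokolov hierarchies, and multi-point correlation
functions}, arXiv:1610.07534.

\bibitem{cll} H.-L. Chang, J.~Li, and W.-P. Li, \emph{Witten's top Chern
class via cosection localization}, Invent. Math. \textbf{200} (2015).

\bibitem{chiodo-k} A.~Chiodo, \emph{The Witten top Chern class via
$K$-theory}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem{chiodo-grr} A.~Chiodo, \emph{Towards an enumerative geometry of
the moduli space of twisted curves and $r$th roots}, Compos. Math.
\textbf{144} (2008).

\bibitem{dw} R.~Dijkgraaf and E.~Witten, \emph{Mean field theory,
topological field theory, and multi-matrix models}, Nuclear Phys. B
\textbf{342} (1990).

\bibitem{dubrovin} B.~Dubrovin, \emph{Geometry of 2D topological field
theories}, Lecture Notes in Math. \textbf{1620}, Springer, 1996.

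\bibitem{dyz} B.~Dubrovin, D.~Yang, and D.~Zagier, \emph{Geometry and
arithmetic of integrable hierarchies of KdV type. I. Integrality},
arXiv:2101.10924.

\bibitem{fsz} C.~Faber, S.~Shadrin, and D.~Zvonkine, \emph{Tautological
relations and the $r$-spin Witten conjecture}, Ann. Sci. \'Ec. Norm.
Sup\'er. (4) \textbf{43} (2010).

\bibitem{fjr} H.~Fan, T.~J. Jarvis, and Y.~Ruan, \emph{The Witten
equation, mirror symmetry, and quantum singularity theory}, Ann. of Math.
(2) \textbf{178} (2013).

\bibitem{fgm} E.~Frenkel, A.~Givental, and T.~Milanov, \emph{Soliton
equations, vertex operators, and simple singularities}, Funct. Anal. Other
Math. \textbf{3} (2010).

\bibitem{gkl} A.~Giacchetto, R.~Kramer, and D.~Lewa\'nski, \emph{A new
spin on Hurwitz theory and ELSV via theta characteristics},
arXiv:2104.05697.

\bibitem{gm} A.~Givental and T.~Milanov, \emph{Simple singularities and
integrable hierarchies}, Progr. Math. \textbf{232}, Birkh\"auser, 2005.

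\bibitem{hertling} C.~Hertling, \emph{Frobenius manifolds and moduli
spaces for singularities}, Cambridge Tracts in Math. \textbf{151},
Cambridge Univ. Press, 2002.

\bibitem{jarvis} T.~J. Jarvis, \emph{Geometry of the moduli of higher spin
curves}, Internat. J. Math. \textbf{11} (2000).

\bibitem{jkv} T.~J. Jarvis, T.~Kimura, and A.~Vaintrob, \emph{Moduli
spaces of higher spin curves and integrable hierarchies}, Compositio Math.
\textbf{126} (2001).

\bibitem{lrz} S.-Q. Liu, Y.~Ruan, and Y.~Zhang, \emph{BCFG
Drinfeld--Sokolov hierarchies and FJRW-theory}, Invent. Math. \textbf{201}
(2015).

\bibitem{ppz} R.~Pandharipande, A.~Pixton, and D.~Zvonkine,
\emph{Relations on $\overline{\mathcal M}_{g,n}$ via $3$-spin structures},
J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{pol} A.~Polishchuk, \emph{Witten's top Chern class on the moduli
space of higher spin curves}, Frobenius manifolds, Aspects Math.
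\textbf{E36}, Vieweg, 2004.

\bibitem{pv} A.~Polishchuk and A.~Vaintrob, \emph{Algebraic construction
of Witten's top Chern class}, Contemp. Math. \textbf{276}, Amer. Math.
Soc., 2001.

\bibitem{teleman} C.~Teleman, \emph{The structure of 2D semi-simple field
theories}, Invent. Math. \textbf{188} (2012).

\bibitem{witten} E.~Witten, \emph{Algebraic geometry associated with
matrix models of two-dimensional gravity}, Topological methods in modern
mathematics, Publish or Perish, 1993.

\bibitem{wu} C.-Z. Wu, \emph{A remark on Kac--Wakimoto hierarchies of
$D$-type}, J. Phys. A \textbf{43} (2010).

\bibitem{zuber} J.-B. Zuber, \emph{On Dubrovin topological field
theories}, Modern Phys. Lett. A \textbf{9} (1994).

\end{thebibliography}

\end{document}
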